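# Smoothing components with no P-modification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár conjectured that every component of the deformation space of a rational surface singularity comes from a P-modification. We disprove this. For infinitely many resolution graphs, every singularity with that graph has a smoothing component in which no smoothing has finitely generated canonical algebra. We also show that finite generation already fails in multiplicity five, the first case beyond Stevens's theorem on quadruple points.

## 1. Introduction

We work over ℂ, with analytic germs except in §6. Let T be a rational surface singularity, and let Z→Δ be a smoothing over a disc with coordinate τ. The threefold Z is normal and is smooth away from the base point o. Its *canonical algebra* is
$$R(Z)=\bigoplus_{m\ge0}R_m,\qquad R_m=\mathcal O_{Z,o}(mK_Z).$$
The elements of $R_m$ are the germs of holomorphic m-canonical forms on Z∖{o}.

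Kollár's conjecture ([Ko, §6.2]; see also [St2, §14] and [PS]) has two forms.

- **(FG)** R(Z) is finitely generated for every smoothing Z of T.
- **(P)** Every irreducible component of the versal base space Def(T) comes from a P-modification.

A P-modification is a proper modification π: U→T with $R^1\pi_*\mathcal O_U=0$ and $K_U$ relatively ample, which admits a ℚ-Gorenstein smoothing. If a component comes from U, then some smoothing Z in that component is the blow-down of a ℚ-Gorenstein smoothing 𝒰 of U. The map 𝒰→Z is small and $K_{\mathcal U}$ is relatively ample, so R(Z) is finitely generated. Thus (P) requires *at least one* smoothing with finitely generated canonical algebra in each component.

### Previous results

The conjecture holds for quotient singularities by Kollár and Shepherd-Barron [KSB], and Stevens verified it for rational quadruple points [St1]. In multiplicity at most three there is only the Artin component. Park and Shin proved (P) for the singularities W(p,q,r) [PS]. Jeon and Shin proved it for weighted homogeneous singularities with n arms and central self-intersection at most −(n+3) [JS].

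In the negative direction, Khurmi announced a conditional counterexample to (FG) [Kh]. The recent preprint [X, Theorem IV] disproves (FG) by constructing homogeneous smoothings. It also exhibits one component that contains smoothings both with and without finite generation. A counterexample to (FG) therefore need not give a counterexample to (P).

I have seen only part of [X], and I compare with the results just quoted. To my knowledge, (P) has remained open and no counterexample to (FG) of multiplicity five was known.

### New results

Let $C=C_1\cup\dots\cup C_n$ be a plane curve germ with smooth branches, and let $l_i>\max_{j\ne i}C_i\cdot C_j$ be integers. For each i, blow up the first $l_i$ infinitely near points of $C_i$, counting the origin. Then contract the exceptional curves that miss the strict transform of C. The result is the sandwiched singularity X(C,l) of [dJvS2]. It is rational, has reduced fundamental cycle, and has multiplicity n+1.

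**Theorem A.** *Suppose that C has at least twelve distinct tangent lines and that $l_i\ge\sum_{j\ne i}C_i\cdot C_j$ for all i. Then Def(X(C,l)) has a smoothing component 𝒞 such that, for every smoothing Z induced by an arc in 𝒞, the algebra R(Z) is not finitely generated. In particular, 𝒞 comes from no P-modification, and (P) is false.*

There is no genericity assumption on the singularity or on the arc.

**Corollary.** *Let n≥12. Consider a star-shaped graph of rational curves with central self-intersection −(n+1) and n arms, each a chain of at least n−3 curves of self-intersection −2. Then (P) fails for every singularity with this resolution graph.*

Indeed, attach a (−1)-curve to the end of each arm and blow down. This presents the singularity as X(C,l), where C is an ordinary n-fold point and the arms have lengths $l_i-2$; see [Sp] and [dJvS2, §1]. In particular, the theorem of Jeon and Shin does not extend to central self-intersection −(n+1).

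**Theorem B.** *For every N≥5 there is a weighted homogeneous rational singularity of multiplicity N, with reduced fundamental cycle, for which (FG) fails. For N=5 its graph has a central (−5)-curve and five chains of (−2)-curves, of lengths 11, 11, 11, 11 and 17.*

We do not decide (P) in multiplicities 5 to 12.

### Method

Prokhorov [Pr, §4] constructs threefolds from a singular surface fibred in rational curves. Because the fibres are one-dimensional, every deformation of the singular point extends to the fibration, and the total space is a conic bundle. He applies this to T-singularities and obtains terminal threefolds.

We apply the same idea to X(C,l), over a whole component of its deformation space. It gives explicit equations for all smoothings in the component. These equations are a form of those of de Jong and van Straten [dJvS1, dJvS2], who also introduced line configurations into the subject.

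The component we choose corresponds to a triangle with three inscribed triangles. Its shape is fixed by the tangent directions of C, so no arc can avoid it. The obstruction is a non-torsion line bundle of degree zero, as in the examples of Zariski [Za] and Cutkosky [Cu].

## 2. Conic bundles and equations

A *datum* over a germ S consists of functions $f_i,g_i,a_{ij}\in\mathcal O_S\{x\}$, for distinct i,j in {1,…,n}, that vanish at the origin and satisfy
$$g_j=(f_i-f_j)\,a_{ij},\qquad g_i(x,0)\not\equiv0 .$$
Put $u_i=y-f_i$. We call $\{u_i=0\}$ the *i-th curve*. Let $Z(f,g)\subset S\times\mathbb C^{n+2}$ be the germ at the origin defined, in coordinates $x,y,z_1,\dots,z_n$, by
$$z_iu_i=g_i,\qquad z_iz_j=a_{ij}z_i+a_{ji}z_j. \tag{1}$$
The second equation can be rewritten as
$$(z_i-a_{ji})(z_j-a_{ij})=a_{ij}a_{ji}. \tag{2}$$
The fibre of Z(f,g) over the origin of $S\times\mathbb C_x$ is the union Λ of the n+1 coordinate axes.

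**Lemma 1.** *Let S be a point or a disc, and put Z=Z(f,g).*

*(a) Z is flat over $S\times\mathbb C_x$, hence Cohen–Macaulay.*

*(b) Where $u_k\neq0$, one can eliminate $z_k=g_k/u_k$ and drop all equations involving $z_k$.*

*(c) If all the functions $g_i(\cdot,\tau)$ have only simple zeros, then the fibre $Z_\tau$ is smooth.*

*(d) Fix τ and a point $(x_0,y_0)$. Let A be the set of curves through this point. Suppose |A|≥2 and $a_{ij}(x_0,\tau)=0$ for all distinct i,j∈A. Then $Z_\tau$ is singular at the point over $(x_0,y_0)$ with $z_i=0$ for i∈A. Its other coordinates are $z_k=a_{ik}(x_0,\tau)$, for any i∈A.*

*Proof.* (a) Put $B=\mathcal O_S\{x\}$. The B-algebra defined by (1) is spanned by 1 and the powers of $y,z_1,\dots,z_n$. Under $z_i\mapsto g_i/(y-f_i)$, these become linearly independent in Frac(B)(y). So the algebra is free over B.

(b) This follows from the identity
$$u_k(z_iz_k-a_{ik}z_i-a_{ki}z_k)=(z_i-a_{ki})(z_ku_k-g_k)-a_{ik}(z_iu_i-g_i).$$

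(c) At a given point, use (b) to drop the indices with $u_k\ne0$. If none remain, $Z_\tau$ is locally the plane. Otherwise fix a remaining index i. For every other remaining j, the functions $a_{ij}$ and $a_{ji}$ are units, because $f_i-f_j$ vanishes and the zeros of $g_i,g_j$ are simple. Then (2) eliminates $z_j$. So $Z_\tau$ embeds locally in the smooth surface $z_iu_i=g_i$, and equals it by dimension.

(d) After dropping the indices outside A, the equations have no linear terms at this point. The embedding dimension is therefore |A|+2>2. ∎

Let T=X(C,l), and choose coordinates in which $C_i=\{y=f_i(x)\}$.

**Lemma 2.** *T≅Z(f,g), where $g_i=x^{l_i}$.*

*Proof.* On the blown-up plane, x vanishes to order 1 along each exceptional curve. The function $u_i$ vanishes to order $l_i$ along the last exceptional curve $E_i$ on $C_i$, and to smaller order along all the others. So $z_i=x^{l_i}/u_i$ is holomorphic near the contracted curves, vanishes on them, and is nonconstant on $E_i$.

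We obtain a finite map T→Z(f,g) that is injective where x≠0. The target is Cohen–Macaulay. It is smooth where x≠0 and along Λ∖{0}, so it is normal. Hence the map is an isomorphism. ∎

The next proposition is the analogue of Prokhorov's construction.

**Proposition 3.** *Let 𝒵→S be a deformation of T over a reduced irreducible germ. Let S′⊂S be an embedded disc over which 𝒵 is given by a datum. Then this datum extends to a datum over S with 𝒵≅Z(f,g).*

*Proof.* Put $z_0=y$ and homogenize (1) in $z_0,\dots,z_n$. This gives a family $X'\to S'\times\mathbb C_x$ of curves in $\mathbb P^{n+1}$, which is flat by the argument of Lemma 1(a). Its central fibre $\bar\Lambda$ consists of n+1 concurrent lines and has arithmetic genus 0. The hyperplane at infinity cuts out disjoint sections $\sigma_0,\dots,\sigma_n$. The function $z_i$ has a simple pole along $\sigma_i$ and no other pole.

Extend x to a function on 𝒵. Since x is a nonzerodivisor on T, the map $\mathcal Z\to S\times\mathbb C_x$ is a flat deformation of Λ.

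There are no local-to-global obstructions for the pointed curve $\bar\Lambda$, because H² vanishes on a curve. In other words, its versal family induces a versal deformation of the singularity Λ. By versality, the classifying map of X′ extends to $S\times\mathbb C_x$ so as to induce 𝒵. We obtain a proper flat family $\pi:X\to S\times\mathbb C_x$, with sections $\sigma_i$, that extends X′ and has germ 𝒵 at the singular point of $\bar\Lambda$.

On $\bar\Lambda$, effective divisors supported at the marked points have H¹=0. By cohomology and base change, $z_i$ extends to a section of $\mathcal O_X(\sigma_i)$, and $1,z_i,z_j$ is a basis of $\pi_*\mathcal O_X(\sigma_i+\sigma_j)$. Hence there are relations
$$z_iz_j=a_{ij}z_i+a_{ji}z_j+b_{ij}\qquad(0\le i<j\le n)$$
extending those on X′. They lift the equations of Λ, so by flatness they define 𝒵.

For i≥1, replace $z_i$ by $z_i-a_{0i}$, which changes nothing over S′. The relations involving y become $z_i(y-f_i)=g_i$. Multiplying one of the remaining relations by $u_iu_j$ gives
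$$g_ig_j=a_{ij}g_iu_j+a_{ji}g_ju_i+b_{ij}u_iu_j .$$
This is a polynomial identity in y, since $1,y,y^2$ is a basis of $\pi_*\mathcal O_X(2\sigma_0)$. The coefficient of y² gives $b_{ij}=0$. Substituting $y=f_i$ and cancelling $g_i$ gives $g_j=(f_i-f_j)a_{ij}$. ∎

## 3. Twelve lines

From now until the end of §5, assume the hypotheses of Theorem A. Select twelve branches with distinct slopes $s_i=f_i'(0)$. Call three of them *sides* and label them by $i\in\mathbb Z/3=\{1,2,3\}$. Call the other nine *chords* and label them by pairs (b,i), with b∈{1,2,3} and i∈ℤ/3.

The nine *special triples* are
$$p(b,i)=\{\,i,\ (b,i-1),\ (b,i)\,\}.$$
Any two indices lie in at most one special triple. Put
$$\varphi_i(s)=\frac{s-s_i}{s-s_{i+1}},\qquad \lambda_b=\prod_{i=1}^3\varphi_i(s_{b,i}),\qquad \lambda=\lambda_1\lambda_2\lambda_3 .$$

**Lemma 4.** *The chords can be labelled so that |λ|≠1 and $\lambda_b\ne1$ for each b.*

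*Proof.* Let Σ be the set of the nine chord slopes. The number λ depends only on the partition of Σ into the three sets $\Sigma_i=\{s_{b,i}\}_b$.

Suppose |λ|=1 for every partition. Exchanging two elements shows that each $|\varphi_i/\varphi_j|$ is constant on Σ. Since $\varphi_1\varphi_2\varphi_3=1$, each $|\varphi_i|$ is constant on Σ. So a level circle of $|\varphi_1|$ and a level circle of $|\varphi_2|$ on the Riemann sphere share nine points, and therefore coincide. Reflection in this circle sends $s_2$ both to $s_1$ and to $s_3$, which is impossible.

Fix a partition with |λ|≠1, and order $\Sigma_1$ and $\Sigma_2$. Since $\varphi_3$ is injective, the condition $\lambda_b\neq1$ forbids at most one value of $s_{b,3}$. By Hall's theorem, a suitable ordering of $\Sigma_3$ exists unless all three b forbid the same value. In that case, exchange $s_{1,2}$ and $s_{2,2}$. Now b=3 still forbids that value and b=1 does not, so a suitable ordering exists. ∎

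Fix such a labelling. A *configuration* is a set of twelve lines $L_i=\{y=s_ix+c_i\}$ such that the lines of each special triple p(b,i) have a common point $P_{b,i}$.

Put $V_i=L_i\cap L_{i+1}$. The chord (b,i) passes through $P_{b,i}\in L_i$ and $P_{b,i+1}\in L_{i+1}$. Therefore
$$x(P_{b,i+1})-x(V_i)=\varphi_i(s_{b,i})\,\bigl(x(P_{b,i})-x(V_i)\bigr). \tag{3}$$

**Lemma 5.** *(a) If the three sides of a configuration are concurrent, then all twelve lines are concurrent.*

*(b) Otherwise, no $P_{b,i}$ is a vertex of the triangle formed by the sides.*

*Proof.* (a) Take the common point as origin. Applying (3) three times gives $x(P_{b,i})=\lambda_b\,x(P_{b,i})$. So every $P_{b,i}$ is the origin.

(b) Write {i,j,k}={1,2,3}, and suppose $P_{b,i}=V=L_i\cap L_j$. By (3), also $P_{b,j}=V$. The two chords of the triple p(b,k) then both pass through V. They have different slopes, so $P_{b,k}=V$. But $V\notin L_k$. ∎

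**Lemma 6.** *There are deformations $f_i(x,\tau)$ of all n branches with the following properties for small τ≠0. The curves meet pairwise transversally. Three of them have a common point exactly when they form a special triple.*

*Proof.* First deform the twelve selected branches to $f_i(x)+\varepsilon_ix+c_i$. The abscissa $x_{ij}(\varepsilon,c)$ of the intersection of two of them vanishes at c=0. Its linear part in c is the corresponding abscissa for the lines $y=(s_i+\varepsilon_i)x+c_i$.

Impose the equation $x_{ij}=x_{ik}$ for each special triple {i,j,k}. By Lemma 5(a), the Jacobian of these nine equations with respect to the nine chord constants is invertible. The solutions therefore form a smooth germ Q with coordinates $(\varepsilon,c_1,c_2,c_3)$.

Suppose that some other triple is concurrent everywhere on Q. Linearizing along c=0 shows that it is concurrent in every configuration with slopes near s. Over the Zariski open set of distinct slopes with all $\lambda_b\ne1$, the configurations form a vector bundle of rank 3. This bundle is irreducible, so the triple is concurrent in all these configurations.

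To get a contradiction, start with a triangle and add three general inscribed triangles, one at a time. Each new chord is a general line, so it misses the earlier intersection points. Each new vertex is a general point of a side, so it misses the earlier chords. Thus only the special triples are concurrent. Moreover $\lambda_b\neq1$, because (3) expresses $\lambda_b$ as a nonconstant function of the three vertices.

A general arc in Q therefore works for the twelve branches. Add the remaining branches one at a time in the form $f_j(x)+c\tau$. Only finitely many values of c produce a tangency, or an incidence with an earlier intersection point, that persists for all τ. ∎

## 4. The component

Consider a datum over S deforming that of Lemma 2. For selected indices i and j, we have $f_i-f_j=\text{unit}\cdot(x-x_{ij})$ with $x_{ij}\in\mathcal O_S$. We introduce three conditions.

**(I)** For each special triple p={i,j,k}, we have $x_{ij}=x_{ik}=x_{jk}$.

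When (I) holds, write $(x_p,y_p)$ for the common point of the three curves, and put
$$h_i=\prod_{p\ni i}(x-x_p),\qquad g_i^\circ=\frac1{h_i}\prod_{j\ne i}(f_i-f_j).$$
The first product runs over special triples. Up to a unit, $g_i^\circ$ is the product of the $f_i-f_j$, with one factor omitted for each special triple containing i.

**(II)** $g_i^\circ$ divides $g_i$ for every i.

**(III)** S is a disc, and for small τ≠0 no three curves other than the special triples have a common point.

**Proposition 7.** *There is a smoothing component 𝒞 of Def(T) such that every smoothing induced by an arc in 𝒞 is given by a datum satisfying (I), (II) and (III).*

*Proof.* Take the $f_i(x,\tau)$ of Lemma 6. For τ≠0 the function $g_i^\circ$ has simple zeros. At τ=0 its order in x is at most $\sum_{j\ne i}C_i\cdot C_j\le l_i$. Multiply it by factors x−cτ with general constants c, and by a unit, to get $g_i$ with $g_i(x,0)=x^{l_i}$ and with simple zeros for τ≠0.

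By Lemma 1(c), Z(f,g) is a smoothing of T. It is induced by an arc γ in Def(T). Let 𝒞 be a reduced irreducible component containing γ.

Apply Proposition 3 to S=𝒞×Δ, with the family pulled back from 𝒞 and with S′ the graph of γ. We obtain a datum over S. The ring $\mathcal O_S$ is a domain.

*Condition (I) holds over S.* For a special triple {i,j,k}, write $g_i=(x-x_{ij})q(x)$. Since $f_i-f_k$ divides $g_i$, we have
$$(x_{ik}-x_{ij})\,q(x_{ik})=0.$$
On S′ we have $x_{ik}=x_{ij}$, and this is a simple zero of $g_i$ for τ≠0. So $q(x_{ik})\ne0$ in $\mathcal O_S$. Hence $x_{ik}=x_{ij}$, and then $x_{jk}$ has the same value.

*Condition (II) holds over S.* Consider the Weierstrass polynomials of the factors $f_i-f_j$ of $g_i^\circ$. Their pairwise resultants are nonzero on S′, so they are pairwise coprime over Frac($\mathcal O_S$). Each divides the Weierstrass polynomial of $g_i$. So their product divides it over the fraction field and, being monic, over $\mathcal O_S$.

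Now take any arc in 𝒞=𝒞×{0} that induces a smoothing. The pulled-back datum satisfies (I) and (II).

Suppose (III) fails. Then for arbitrarily small τ≠0 there is a point such that the set A of curves through it has at least three elements and is not a special triple. For any distinct i,j∈A, there is k∈A∖{i,j} such that {i,j,k} is not special. By (II), $(f_i-f_j)(f_i-f_k)$ divides $g_i$, so $a_{ji}$ vanishes at the point. Lemma 1(d) then gives singular points of $Z_\tau$ tending to o. This is impossible in a smoothing. ∎

## 5. Proof of Theorem A

Let Z=Z(f,g) be a smoothing of T satisfying (I), (II) and (III). We show that R(Z) is not finitely generated. Put
$$\Omega=dx\wedge dy\wedge d\tau,\qquad \Theta=\frac{\Omega^{\otimes2}}{u_1\cdots u_n}.$$

### Step 1. The limit configuration

Translate x and y by functions of τ so that sides 1 and 2 meet at (0,0) for all τ. Let e≥1 be the least order of vanishing of $f_i(0,\tau)$ among the twelve selected indices. It is finite by (III).

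Put $\xi=x/\tau^e$ and $\eta=y/\tau^e$. The twelve curves become
$$\eta=\tau^{-e}f_i(\tau^e\xi,\tau).$$
These equations are holomorphic at τ=0. There they define a configuration of lines $\eta=s_i\xi+c_i$, with $c_1=c_2=0$ and some $c_i\neq0$. By Lemma 5, the limit sides form a genuine triangle, and none of the nine points $P_{b,i}$ is a vertex. Points on the same side may coincide.

It follows that, for distinct sides i and j,
$$h_i(x_{ij}(\tau),\tau)=\tau^{3e}\bigl(\kappa_{ij}+O(\tau)\bigr),\qquad \kappa_{ij}=\prod_{b=1}^3\bigl(\xi(L_i\cap L_j)-\xi(P_{b,i})\bigr)\ne0. \tag{4}$$
By (3),
$$\prod_{i=1}^3\frac{\kappa_{i+1,i}}{\kappa_{i,i+1}}=\lambda. \tag{5}$$

### Step 2. Functions vanishing at the nine points

*Claim. For each r≥1 there is $F_r\in\mathbb C\{x,y,\tau\}$ such that*
$$F_r\in(x-x_p,\,y-y_p)^r\ \text{ for all special } p,\qquad F_r(0,0,\tau)=\text{unit}\cdot\tau^{e(3r+1)}. \tag{6}$$

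Consider ℙ²×Δ with affine coordinates ξ,η. The nine triple points define sections, which are disjoint for τ≠0 by (III). Blow them up one after another, taking strict transforms at each stage. This gives a smooth proper family 𝒴→Δ.

Near its three sections, each side is a surface that is smooth over Δ, and its strict transforms are isomorphic to it. So in the central fibre, each centre is a smooth point of the strict transform of the triangle, and three centres lie on each side. The final strict transform G of the triangle is therefore an anticanonical cycle of three (−2)-curves on $\mathcal Y_0$. In particular, G is nef.

Let H be the pull-back of a line. Kawamata–Viehweg vanishing gives $H^1(\mathcal Y_0,H+rG)=0$ for all r≥0. Hence, for r≥1, every section of $(H+rG)|_G$ lifts to $\mathcal Y_0$. This bundle has degree 1 on each component of G, so the values of a section at the three nodes can be prescribed arbitrarily. Choose a section on $\mathcal Y_0$ that is nonzero at the vertex (0,0).

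By the same vanishing, this section extends to a section of $H-rK_{\mathcal Y/\Delta}$ near $\mathcal Y_0$. The extension is a polynomial Φ(ξ,η,τ) of degree at most 3r+1 in ξ,η, with holomorphic coefficients. It has multiplicity at least r at the nine points for τ≠0, and Φ(0,0,0)≠0. Then
$$F_r=\tau^{e(3r+1)}\,\Phi(x/\tau^e,\,y/\tau^e,\,\tau)$$
is holomorphic and satisfies (6).

### Step 3. The form $F_r\Theta^r$ lies in $R_{2r}$

A pole can occur only along a prime divisor E⊂Z on which some $u_i$ vanishes. Let A be the set of such i. We have E≠T, because $z_iu_i=x^{l_i}$ on T.

For i∈A, the function $g_i$ vanishes on E. So near a general point of E we have $x=x_0(\tau)$ on E, for some holomorphic function $x_0$. Writing $\Omega=d(x-x_0)\wedge du_i\wedge d\tau$ gives
$$\operatorname{ord}_E\Omega\ \ge\ \operatorname{ord}_E(x-x_0)+\operatorname{ord}_Eu_i-1\ \ge\ \operatorname{ord}_Eu_i .$$
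Thus $\Omega^{\otimes 2}$ cancels the poles coming from any two of the $u_i$. This settles the case |A|≤2.

Otherwise A is a special triple p, by (III). The functions $u_i$ with i∈p generate the ideal $(x-x_p,y-y_p)$. Hence $\operatorname{ord}_EF_r\ge r\min_{i\in p}\operatorname{ord}_Eu_i$, which cancels the remaining pole.

### Step 4. A cycle of three surfaces

The functions $f_i$ and $g_i^\circ$ form a datum, with coefficients $a^\circ_{ij}$. Put Z°=Z(f,g°). By (II), multiplying each $z_i$ by $g_i/g_i^\circ$ defines a morphism
$$\nu:Z^\circ\to Z$$
that preserves x, y and τ. The set ν⁻¹(o) lies in the curve {x=τ=0}. By Hartogs' theorem, every element of $R_m$ pulls back to a holomorphic form on the smooth locus of Z°.

For distinct sides i and j, define $W_{ij}\subset Z^\circ$ by
$$x=x_{ij},\quad y=f_i,\quad z_k=a^\circ_{ik}\ \ (k\ne i,j),\quad (z_i-a^\circ_{ji})(z_j-a^\circ_{ij})=a^\circ_{ij}a^\circ_{ji}.$$
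The equations of Z° hold on $W_{ij}$ by Lemma 1(b) for τ≠0, and by continuity for τ=0.

Along $x=x_{ij}$, the functions $a^\circ_{ij}$ and $a^\circ_{ji}$ vanish at τ=0, and by (III) they do not vanish for small τ≠0. So $W_{ij}$ is a normal surface singularity of type A. Its fibre over τ=0 is $\Lambda_i\cup\Lambda_j$, where $\Lambda_i$ denotes the $z_i$-axis.

We compute Θ on Z° near the points of $W_{ij}\setminus\{0\}$.

*Points with τ≠0.* Here $u_k\ne0$ for k≠i,j, by (III). Put $w=1-z_i/a^\circ_{ji}$, which is a unit by (2). The equations reduce to
$$u_j=wu_i,\qquad z_j=a^\circ_{ij}(1-1/w).$$
Since $u_i,u_j,\tau$ are coordinates on ℂ³, the space Z° is smooth here, with coordinates $u_i,w,\tau$. Moreover
$$\Theta=\text{unit}\cdot(du_i\wedge dw\wedge d\tau)^{\otimes2}.$$

*Points of $\Lambda_i\setminus\{0\}$.* Here (1) can be solved for y and the other $z_k$. So Z° is smooth, with coordinates $x,z_i,\tau$. We have
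$$u_i=g_i^\circ/z_i,\qquad u_k=(f_i-f_k)(1-a^\circ_{ki}/z_i)\quad(k\ne i).$$
Thus $u_1\cdots u_n=\text{unit}\cdot(g_i^\circ)^2h_i$, while $\Omega=\text{unit}\cdot g_i^\circ\,dx\wedge dz_i\wedge d\tau$. Therefore
$$\Theta=\text{unit}\cdot h_i^{-1}\,(dx\wedge dz_i\wedge d\tau)^{\otimes2}.$$

Now let $\omega\in R_{2r}$ and put $F=\nu^*\omega/\Theta^r$. The two computations show that F is holomorphic near $W_{ij}\setminus\{0\}$, and that $F/h_i^r$ is holomorphic near $\Lambda_i\setminus\{0\}$. By (4), the function
$$\rho_{ij}(\omega)=\tau^{-3er}F|_{W_{ij}}$$
is holomorphic on $W_{ij}\setminus\{0\}$. By normality it is holomorphic on $W_{ij}$.

*Claim. If r≥1, then $\rho_{ij}(\omega)$ vanishes at the origin.*

By (4), the restriction of $\rho_{ij}(\omega)$ to $\Lambda_i\setminus\{0\}$ equals $\kappa_{ij}^r\,(F/h_i^r)|_{\Lambda_i}$. Hence $(F/h_i^r)|_{\Lambda_i}$ extends across the origin, with some value $v_i$ that does not depend on j. Evaluating along both axes of $W_{ij}$ gives
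$$\kappa_{ij}^r\,v_i=\rho_{ij}(\omega)(0)=\kappa_{ji}^r\,v_j .$$
Going around the triangle and using (5), we get $v_1=\lambda^rv_1$. Since |λ|≠1, all the $v_i$ are zero. This proves the claim.

### Step 5. Conclusion

The map $\rho_{12}$ is a ring homomorphism from $\bigoplus_rR_{2r}$ to the local ring of $W_{12}$. It sends homogeneous elements of positive degree into the maximal ideal 𝔪.

Suppose R(Z) is finitely generated. Then so is its even Veronese subalgebra, say by elements with $r\le r_0$. It follows that
$$\rho_{12}(R_{2r})\subset\mathfrak m^{\lceil r/r_0\rceil}.$$
But Step 3 and (6) give $\rho_{12}(F_r\Theta^r)=\text{unit}\cdot\tau^e$ for every r≥1. So the nonzero function $\tau^e$ lies in every power of 𝔪, contradicting Krull's intersection theorem.

Together with Proposition 7, this proves Theorem A. ∎

## 6. Proof of Theorem B

Put n=N−1≥4. In this section we work algebraically.

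### The surface

On ℙ¹×ℙ¹, with coordinates (x,y), let F be the class of {x=const} and H the class of {y=const}. Choose the following curves:

- $C_1=\{y=x\}$ and $C_2=\{y=2x\}$;
- general curves $C_3,\dots,C_n\in|H+F|$;
- a general curve $C_0\in|H+(2n-1)F|$.

All are sections of the projection to x. Their union is nodal, and its nodes lie on distinct fibres.

Let Y be the blow-up of the 2n² points of $C_0\cap(C_1\cup\dots\cup C_n)$. Let G⊂Y be the strict transform of $C_1+\dots+C_n$. Let S→Y be the blow-up of the nodes of G. We use the same letters for divisor classes and their pull-backs.

The strict transforms $\sigma_0,\dots,\sigma_n\subset S$ are disjoint. They have $\sigma_i^2=-d_i$, where
$$d_0=2(n-1)^2,\qquad d_i=4(n-1)\quad(i\ge1).$$
Put $S^\circ=S\setminus\bigcup\sigma_i$. We need four facts.

**(i)** *G is nef, G·F=n, and $G\cdot\sigma_i=0$ for all i.*

The degree of G on each of its components is 2n−2n=0, so G is nef. Its degree on the strict transform of $C_0$ is 2n²−2n²=0.

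**(ii)** *On Y, the divisor aG+jF is ample for all a,j>0.*

Both G and F are nef, G·F>0, and G is positive on every component of a fibre. Apply Nakai's criterion.

**(iii)** *The line bundle $\mathcal O_G(G)$ is not torsion.*

The blown-up points are cut out on $C_1+\dots+C_n$ by $C_0$. Hence $\mathcal O_G(G)=\mathcal O_G((n-1)(H-F))$. On $C_1\cup C_2$, the class H−F is represented by {y=1}−{x=1}. If its k-th multiple is principal, the corresponding function is constant on $C_1$ and is a constant multiple of $((2x-1)/(x-1))^k$ on $C_2$. Comparing its values at the two nodes x=0 and x=∞ gives $2^k=1$, so k=0.

**(iv)** *On S° we have $2(n-1)K_S\sim(n-3)G+4(n-1)(n-2)F$.*

Let E′ and E″ be the reduced exceptional divisors of the first and second blow-ups. Then $K_S=-2H-2F+E'+E''$. Modulo the $\sigma_i$, we have
$$E'\sim H+(2n-1)F,\qquad 2E''\sim G\sim(n-1)(H-F).$$
Substituting gives (iv).

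### The smoothing

Now let F denote a fixed smooth fibre of S. Put
$$D_j=jF+\sum_i\lfloor j/d_i\rfloor\sigma_i,\qquad A=\bigoplus_{j\ge0}H^0(S,D_j)\,\tau^j,\qquad Z=\operatorname{Spec}A.$$
For j≥1, the divisor $D_j-F$ is obtained from $D_{j-1}$ by adding the curves $\sigma_i$ with $d_i\mid j$. It has degree −1 on each of them. So $D_j-F$ and $D_{j-1}$ have the same cohomology.

Restricting to F and using induction, we get $H^1(S,D_j)=0$ for all j≥0, and
$$A/\tau A=\bigoplus_{j\ge0}H^0\Bigl(\mathbb P^1,\ \sum_i\lfloor j/d_i\rfloor Q_i\Bigr),\qquad Q_i=F\cap\sigma_i .$$
By Pinkham's description of graded surface singularities [Pi], this is the ring of a normal singularity T with a star-shaped graph. The central curve has self-intersection −N, and the N arms are chains of $d_i-1$ curves of self-intersection −2.

The fundamental cycle is reduced, with arithmetic genus 0 and square −N. So T is rational of multiplicity N. For N=5 the arm lengths are 17, 11, 11, 11, 11. The graded ring A is finitely generated because A/τA is.

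For small rational ε>0, the divisor $F+\sum(1/d_i-\varepsilon)\sigma_i$ is ample. Indeed, it is positive on its own components, and every other curve meets its support. Hence U=S°∖F is affine, and Z∖T=U×ℂ\*. So τ: Z→ℂ is a smoothing of T.

### The canonical algebra

Let w be a local equation of F. The description of A/τA gives $\operatorname{ord}_T(\psi\tau^j)=\operatorname{ord}_F\psi+j$ for ψ∈ℂ(S). So at the generic point of T, the variety Z is locally S×ℂ\*, with coordinate τ/w on the second factor.

A homogeneous rational m-canonical form on Z can be written as $\tau^j\,\theta\otimes(d\tau/\tau)^m$, where θ is a rational m-canonical form on S. It is regular in codimension one exactly when θ is regular on U and $\operatorname{ord}_F\theta\ge-j$. Therefore
$$H^0(Z,mK_Z)=\bigoplus_{j\in\mathbb Z}H^0(S^\circ,mK_S+jF).$$

Suppose the analytic local algebra R(Z) is finitely generated. Then so is its quotient by the maximal ideal of o. By graded Nakayama, the global canonical algebra is finitely generated too. Passing to a Veronese subalgebra and using (iv), we find that
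$$M=\bigoplus_{r\ge0,\ j\in\mathbb Z}M_{r,j},\qquad M_{r,j}=H^0\bigl(S^\circ,\ r(n-3)G+jF\bigr),$$
is a finitely generated ℂ-algebra. Note that n−3>0.

Intersecting with G and using (i) shows that $M_{r,j}=0$ for j<0.

Let E⊂S be the exceptional curve over a node of G. We claim that every element of $M_{r,0}$ with r>0 vanishes on E∩S°. The curves $\sigma_i$ are disjoint, negative and orthogonal to G, so such a section has no poles along them. It therefore comes from Y. The bundle $\mathcal O_G(r(n-3)G)$ has degree 0 on each component of the connected curve G, and it is nontrivial by (iii). So the section vanishes on G, and hence on E.

Choose finitely many bihomogeneous generators of M. There is δ>0 such that every generator not vanishing identically on E has bidegree (r,j) with j≥δr. The same inequality then holds for every bihomogeneous element of M that does not vanish identically on E.

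Now take 0<j<δr. By (ii), a large multiple of r(n−3)G+jF is base point free. It has a section that does not vanish identically on E, and the bidegree of this section violates the inequality. This contradiction proves Theorem B. ∎

## References

- [Cu] S. D. Cutkosky, *Weil divisors and symbolic algebras*, Duke Math. J. 57 (1988).
- [dJvS1] T. de Jong, D. van Straten, *On the deformation theory of rational surface singularities with reduced fundamental cycle*, J. Algebraic Geom. 3 (1994).
- [dJvS2] T. de Jong, D. van Straten, *Deformation theory of sandwiched singularities*, Duke Math. J. 95 (1998), 451–522.
- [JS] J. Jeon, D. Shin, *Deformations of weighted homogeneous surface singularities with big central node*, preprint, 2022.
- [Kh] A. Khurmi, talk on smoothings of rational singularities with non-finitely generated canonical algebra, Valley Geometry Seminar, UMass Amherst, 13 May 2025.
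- [Ko] J. Kollár, *Flips, flops, minimal models, etc.*, Surveys in Differential Geometry 1 (1991), 113–199.
- [KSB] J. Kollár, N. I. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).
- [Pi] H. Pinkham, *Normal surface singularities with ℂ\* action*, Math. Ann. 227 (1977).
- [Pr] Yu. Prokhorov, *On semistable Mori contractions*, arXiv preprint, May 2003.
- [PS] H. Park, D. Shin, *Deformations of sandwiched surface singularities and the minimal model program*, arXiv:2205.11165.
- [Sp] M. Spivakovsky, *Sandwiched singularities and desingularization of surfaces by normalized Nash transformations*, Ann. of Math. 131 (1990).
- [St1] J. Stevens, *Partial resolutions of rational quadruple points*, Internat. J. Math. 2 (1991).
- [St2] J. Stevens, *Deformations of Singularities*, Lecture Notes in Math. 1811, Springer, 2003.
- [X] *Smoothing components of normal surface singularities and Kollár's conjecture*, arXiv:2612.16025.
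- [Za] O. Zariski, *The theorem of Riemann–Roch for high multiples of an effective divisor on an algebraic surface*, Ann. of Math. 76 (1962).
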